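\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ehz}{c_{\rm EHZ}}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\sys}{sys}

\title{The Gromov width of convex domains with finite symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Gromov width of a convex body in $\R^{2n}$ can be smaller than the minimal action of a closed characteristic on its boundary, but the two agree if the body is invariant under the Hopf circle action. We show that a finite group of symmetries is already enough. In dimension four, all ball normalized capacities coincide on convex bodies invariant under the quaternion group of order eight. This answers a question of Chaidez and Tanny. In dimension $2n$, the Gromov width equals the minimal action for every convex body invariant under multiplication by $e^{2\pi i/k}$, provided that $k\ge C_0n^3$ for an absolute constant $C_0$.
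\end{abstract}

\section{Introduction}

Gromov's non-squeezing theorem \cite{Gro} shows that a domain in $\R^{2n}=\C^n$ has a symplectic size which is not determined by its volume. Ekeland and Hofer \cite{EH} axiomatized this notion. Let $\omega(u,v)=\langle iu,v\rangle$ be the standard symplectic form, and put $B(a)=\{\pi|z|^2\le a\}$ and $Z(a)=\{\pi|z_1|^2\le a\}$. A function $c$ from subsets of $\R^{2n}$ to $[0,\infty]$ is a \textbf{ball normalized capacity} if it has three properties.
\begin{description}
\item{(Monotonicity)} $c(X)\le c(X')$ whenever $X$ embeds symplectically into $X'$.
\item{(Conformality)} $c(rX)=r^2c(X)$ for all $r>0$.
\item{(Normalization)} $c(B(1))=c(Z(1))=1$.
\end{description}
Every such function lies between the \textbf{Gromov width} and the \textbf{cylindrical capacity},
\[
c^{\min}(X)=\sup\{a\mid B(a)\hookrightarrow X\},\qquad c^{\max}(X)=\inf\{a\mid X\hookrightarrow Z(a)\}.
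\]
One example is the Hofer--Zehnder capacity. On a smooth convex body $K$ it equals the minimal action of a closed characteristic on $\partial K$, see \cite{HZ}. We denote this number, extended by continuity to all convex bodies, by $\ehz(K)$.

It was long conjectured that $c^{\min}=c^{\max}$ on convex bodies. The equality $c^{\min}(K)=\ehz(K)$ alone implies Viterbo's inequality \cite{V},
\begin{equation}\label{eq:viterbo}
\ehz(K)^n\le n!\operatorname{vol}(K).
\end{equation}
Haim-Kislev and Ostrover \cite{HO} found a convex body violating \eqref{eq:viterbo}, so this equality is false in general. The conjecture does hold for convex bodies invariant under multiplication by all unit complex numbers, by an argument of Ostrover \cite[Proposition 1.4]{GHR}. In \cite[\S1.1]{HO} it is asked how far this symmetry assumption can be relaxed. We study the following form of that problem.

\begin{question}\label{q:finite}
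Can invariance under a finite group force $c^{\min}(K)=\ehz(K)$ for convex bodies $K\subset\R^{2n}$?
\end{question}

The main known cases of the equality require a continuous symmetry \cite{GHR,CGH,MRV}, or $C^2$-closeness to the ball \cite{ABE}, or that $K$ be the Lagrangian product of a symmetric body and its polar \cite{OAI}. Ostrover's argument uses a round inscribed ball. Under a finite symmetry this ball is generally too small, and a nonlinear embedding is needed.

Identify $\R^4$ with the quaternions $\mathbb H$, so that the complex structure is left multiplication by $\mathbf i$. Let $Q=\{\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k\}$ act by left multiplication. Chaidez and Tanny \cite{CT} studied \eqref{eq:viterbo} for $Q$-invariant bodies by relating it to Pu's systolic inequality, and they raised a specific case of Question \ref{q:finite}.

\begin{question}[{\cite[Question 26]{CT}}]\label{q:CT}
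Is $c^{\min}(K)=\ehz(K)$ for every $Q$-invariant convex body $K\subset\mathbb H$?
\end{question}

We first answer Question \ref{q:CT}.

\begin{theorem}\label{thm:dim4}
If $K\subset\R^4$ is a $Q$-invariant convex body, then $c^{\min}(K)=\ehz(K)=c^{\max}(K)$. Hence all ball normalized capacities coincide on $K$.
\end{theorem}

The second equality holds for every convex body in $\R^4$, by Abbondandolo, Edtmair and Kang \cite{AEK}. We deduce the first from a symplectic strengthening of Pu's inequality. All Finsler metrics below are smooth, strongly convex and reversible. For such a metric $F$ on $\RP$, let $D^*_F\subset T^*\RP$ be its unit codisk bundle and let $\sys(F)$ be the length of a shortest noncontractible loop. Let $D^*(a)$ be the unit codisk bundle of the round metric with systole $a$.

\begin{theorem}\label{thm:finsler}
If $0<a<\sys(F)$, then there is a symplectomorphism of $T^*\RP$, equal to the identity near the zero section, which maps $D^*(a)$ into $D^*_F$.
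\end{theorem}

Comparing volumes recovers Ivanov's Finsler version of Pu's inequality \cite{Iv}. Our last theorem answers Question \ref{q:finite} in every dimension.

\begin{theorem}\label{thm:hdim}
There is an absolute constant $C_0$ with the following property. If $k\ge C_0n^3$ is an integer and $K\subset\C^n$ is a convex body with $e^{2\pi i/k}K=K$, then $c^{\min}(K)=\ehz(K)$. In particular, $K$ satisfies \eqref{eq:viterbo}.
\end{theorem}

\begin{rmk}
No smoothness or curvature bound is assumed. For polytopes with either symmetry, the Gromov width is therefore given by Haim-Kislev's formula \cite{HK} for $\ehz$. We have not optimized the bound on $k$, and our methods do not settle the centrally symmetric case $k=2$.
\end{rmk}

The strategy resembles that of Gutt and Ramos \cite{GR}. They prove that capacities agree by comparing the two extremal ones. To estimate the smaller one on a convex toric domain, they inscribe a simpler domain without losing capacity, and then embed an ellipsoid nonlinearly into it. Our proofs have two similar steps. As we have no moment image in which to draw the inscribed domain, we build it from a family of curves.

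Several ideas are borrowed. The passage from $K$ to a Finsler metric is that of \cite{CT}. Lemma \ref{lem:crofton} rests on Ivanov's cyclic ordering of distance functions \cite{Iv} and is a continuous version of a theorem of Lins \cite{Li}. Sabourau \cite{Sa} combined Crofton's formula with curve shortening to deform Zoll metrics. Here the metrics need not be Zoll, and the main point is the monotonicity formula \eqref{eq:monotone}. The proof of Theorem \ref{thm:hdim} adapts the averaging and Moser arguments of \cite{AB,ABE}. Their bounds on derivatives are replaced by Lemma \ref{lem:exchange}, a cut-and-paste argument in the spirit of \cite{AK,HK}.

Section \ref{sec:deform} contains the embedding criterion used in both proofs. Theorems \ref{thm:finsler} and \ref{thm:dim4} are proved in Section \ref{sec:dim4}. In Section \ref{sec:loops} we construct a family of loops, and in Section \ref{sec:hdim} we use it to prove Theorem \ref{thm:hdim}.

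\section{Deformations of star-shaped domains}\label{sec:deform}

By monotonicity and conformality, it suffices to prove Theorems \ref{thm:dim4} and \ref{thm:hdim} for a dense set of invariant bodies. So we assume from now on that $\partial K$ is smooth and positively curved. Since $c^{\min}\le\ehz$, we only have to embed balls.

Let $(W,\lambda)$ be either $\R^{2n}\setminus\{0\}$ with $\lambda=\frac12\omega(x,dx)$, or the complement of the zero section in $T^*\RP$ with its canonical form. A Hamiltonian on $W$ is \emph{homogeneous} if it has degree two in the first case, and degree one along the fibers in the second. A \emph{star-shaped domain} is the closure of $\{H\le1\}$ for a smooth positive homogeneous $H$. We define Hamiltonian vector fields by $d\lambda(\cdot,X_H)=dH$. Then $\lambda(X_H)=H$, so $X_H$ is the Reeb field on $\{H=1\}$.

We write $X\preceq X'$ if an isotopy generated by homogeneous Hamiltonians takes $X\cap W$ into $X'$. This relation is transitive. We can cut off the Hamiltonians near the origin or the zero section without changing the motion of $\partial X$. So $X\preceq X'$ yields a global symplectomorphism which takes $X$ into $X'$ and is the identity near the origin or the zero section.

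The next lemma is a form of Moser's argument.

\begin{lem}\label{lem:deform}
Let $X_s$, $s\in[0,1]$, be a smooth family of star-shaped domains, and let $\iota_s:S\to\partial X_s$ be a smooth family of diffeomorphisms. Let $R_s$ be the Reeb field of $\alpha_s=\iota_s^*\lambda$ and let $\varphi_s^t$ be its flow. Suppose that there are $T>0$ and a smooth family of functions $h_s$ on $S$ such that $u_s=(\partial_s\alpha_s+dh_s)(R_s)$ satisfies
\[
\int_0^Tu_s\circ\varphi_s^t\,dt\ge0
\]
everywhere. Then $X_0\preceq X_1$.
\end{lem}

\begin{proof}
Adding $\frac1T\int_0^T(T-t)\,u_s\circ\varphi^t_s\,dt$ to $h_s$ replaces $u_s$ by its time average. So we may assume that $u_s\ge0$. Let $H_s$ define $X_s$ and put $w_s=\partial_s\iota_s$. Then
\[
\partial_s\alpha_s=d\lambda(w_s,d\iota_s\,\cdot)+d(\lambda(w_s)),\qquad d\lambda(w_s,X_{H_s})=dH_s(w_s)=-\partial_sH_s.
\]
Let $f_s$ be the homogeneous Hamiltonian with $f_s\circ\iota_s=h_s+\lambda(w_s)$. The inequality $u_s\ge0$ says that $\partial_sH_s\le df_s(X_{H_s})=-dH_s(X_{f_s})$. Hence $H_s$ does not increase along the isotopy generated by $f_s$.
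\end{proof}

\section{Capacities of 4-dimensional domains with quaternionic symmetry}\label{sec:dim4}

We start with Theorem \ref{thm:finsler}. The inscribed domain will be the codisk bundle of a metric which counts intersections with simple curves.

Let $\Sigma$ be the unit tangent bundle of the round $S^2$, with its Liouville measure $\nu$. We regard Finsler metrics on $\RP$ as functions on $\Sigma$. Let $E$ and $N$ be the horizontal vector fields which move $v\in\Sigma$ in the direction of $v$ and of its positive normal. Let $V=\partial_\theta$ generate the rotation of the fibers. These fields preserve $\nu$, and
\begin{equation}\label{eq:comm}
[V,E]=N,\qquad[V,N]=-E.
\end{equation}
The words \emph{even} and \emph{odd} refer to the involution $v\mapsto-v$ of each fiber. The field $V$ preserves parity, while $E$ and $N$ reverse it.

Fix a smooth positive probability density $\phi$ on $SO(3)$. For a compact piecewise smooth curve $\gamma\subset\RP$, let $\tilde\gamma\subset\Sigma$ consist of the unit tangent vectors, with both orientations, to its preimage in $S^2$. Let $ds$ be round arclength, and define a function $m_\gamma$ on $\Sigma$ by
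\begin{equation}\label{eq:density}
\int_\Sigma u\,m_\gamma\,d\nu=2\int_{SO(3)}\Big(\int_{g\tilde\gamma}u\,ds\Big)\phi(g)\,dg\qquad\text{for all }u\in C^0(\Sigma).
\end{equation}
Since $SO(3)$ acts simply transitively on $\Sigma$, the value $m_\gamma(v)$ is the integral over $\tilde\gamma$ of a fixed smooth positive kernel. So $m_\gamma$ is smooth, positive and even. On each fiber put
\[
F_\gamma(\theta)=\frac14\int_0^{2\pi}|\sin(\theta-\theta')|\,m_\gamma(\theta')\,d\theta'.
\]
Then $(1+V^2)F_\gamma=m_\gamma>0$, so $F_\gamma$ is a Finsler metric on $\RP$. By Crofton's formula, the $F_\gamma$-length of an arc $c$ is
\begin{equation}\label{eq:crofton}
\int_{SO(3)}\#(c\cap g\gamma)\,\phi(g)\,dg.
\end{equation}
The kernel description shows that $F_\gamma\in C^0(\Sigma)$ depends continuously on $\gamma$ in the $C^1$ topology, and that $F_\gamma\le C_\phi\operatorname{length}(\gamma)$ on $\Sigma$.

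\begin{lem}\label{lem:crofton}
Let $F$ be a Finsler metric on $\RP$ and let $\epsilon>0$. There are a density $\phi$, finitely many smooth simple noncontractible closed curves $\gamma_j$, and weights $w_j>0$ such that
\[
\sum_jw_j\ge(1-\epsilon)\sys(F),\qquad\sum_jw_jF_{\gamma_j}\le(1+\epsilon)F.
\]
\end{lem}

\begin{proof}
It suffices to obtain errors of order $\epsilon$. Choose $\phi$ so concentrated near the identity that $\int F(g^{-1}v)\phi(g)\,dg\le(1+\epsilon)F(v)$ for all $v$.

Put $\ell=\sys(F)$. A shortest noncontractible loop is a simple closed geodesic, and its preimage bounds a closed disk $D\subset S^2$. Identify $\partial D$ with $\R/2\ell\Z$ by $F$-arclength, and let $d$ be the length metric of $(D,F)$. No path between antipodal points is shorter than $\ell$, so $d$ restricts to the usual distance on $\R/2\ell\Z$. For a large integer $M$ put $\delta=\ell/M$, and define
\[
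x_i=i\delta\in\partial D,\qquad f_i=d(x_{i+1},\cdot)-d(x_i,\cdot),\qquad i\in\Z/2M.
\]
We claim that for all $y,y'\in D$,
\begin{equation}\label{eq:lip}
\sum_i|f_i(y)-f_i(y')|\le4\,d(y,y').
\end{equation}
Let $u=d(\cdot,y)-d(\cdot,y')$. Along a shortest path from $z$ to $y$ we have $u\le u(z)$, and along a shortest path from $z$ to $y'$ we have $u\ge u(z)$. Suppose that $z_1,\dots,z_4\in\partial D$ are in cyclic order and that $u(z_1),u(z_3)<b<u(z_2),u(z_4)$. Then $z_1$ is joined to $z_3$ within $\{u<b\}$, and $z_2$ to $z_4$ within $\{u>b\}$. This is impossible in a disk. So the cyclic sequence $u(x_i)$ crosses each generic level at most twice. Its total variation is the left side of \eqref{eq:lip}, and $|u|\le d(y,y')$. The claim follows.

By mollification we get smooth functions $\tilde f_i$ on $D$ with
\[
|\tilde f_i-f_i|\le\epsilon\delta,\qquad\sum_i|d\tilde f_i|\le4(1+\epsilon)F.
\]
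Let $t$ be a regular value of $\tilde f_i$ and of $\tilde f_i|_{\partial D}$ with $|t|<(1-\epsilon)\delta$, and let $\Gamma_{i,t}\subset\RP$ be the image of $\tilde f_i^{-1}(t)$. The coarea formula along arcs and \eqref{eq:crofton} give
\[
\frac14\sum_i\int_{-(1-\epsilon)\delta}^{(1-\epsilon)\delta}F_{\Gamma_{i,t}}\,dt\le(1+\epsilon)^2F.
\]
The total weight on the left is $(1-\epsilon)\ell$. Take Riemann sums over compact intervals of regular values. This gives finitely many level sets $\Gamma_j$ and weights $w_j$ with $(1-2\epsilon)\ell\le\sum w_j\le\ell$ and $\sum w_jF_{\Gamma_j}\le(1+\epsilon)^3F$.

Let $I_i=[x_i,x_{i+1}]$. On the two components of $\partial D\setminus(I_i\cup I_{i+M})$, the function $f_i$ equals $\delta$ and $-\delta$. So $\tilde f_i^{-1}(t)$ has an odd number of endpoints on each of the antipodal arcs $I_i$ and $I_{i+M}$, and none elsewhere. One of its components therefore joins these two arcs. Discard the other components, which only decreases $F_{\Gamma_j}$. Close up the remaining one in $\RP$ along the image of $I_i$. The result is simple and noncontractible.

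The closing arcs increase $\sum w_jF_{\Gamma_j}$ by at most a constant times $\ell\delta$. The constant depends only on $F$ and $\phi$, so the increase is at most $\epsilon F$ for large $M$. Finally we round off the corners, with arbitrarily small error.
\end{proof}

\begin{lem}\label{lem:csf}
Let $\gamma_j$ be finitely many smooth simple noncontractible closed curves, let $w_j>0$, and put $F^0=\sum w_jF_{\gamma_j}$. Then $D^*(a)\preceq D^*_{F^0}$ for every $a<\sum w_j$.
\end{lem}

\begin{proof}
The preimage of $\gamma_j$ is a simple closed curve which bisects the area of the round $S^2$. By the theorems of Gage and Grayson \cite{Ga,Gra}, the curve shortening flow of such a curve exists for all time and converges smoothly to a great circle. The flow preserves antipodal symmetry, so we obtain curves $\gamma_j^t\subset\RP$ converging to projective lines. Put $F^t=\sum w_jF_{\gamma_j^t}$. We first show that $D^*_{F^t}\preceq D^*_{F^0}$.

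Consider a closed curve with round geodesic curvature $\kappa$. Its lift to $\Sigma$ has tangent vector $E+\kappa V$. If the curve moves with normal velocity $\psi$, then its lift moves with velocity $\psi N+\psi'V$, and $ds$ changes at the rate $-\kappa\psi$. Integrating by parts, we find for $u\in C^\infty(\Sigma)$ that
\begin{equation}\label{eq:variation}
\frac d{dt}\int u\,ds=\int\psi\,\big(Nu-EVu-\kappa(1+V^2)u\big)\,ds.
\end{equation}
For $p=0,1,2$, define $m_p$ by replacing $ds$ with $\kappa^p\,ds$ in \eqref{eq:density} and summing over the curves $\gamma_j^t$ with weights $w_j$. These functions are smooth on $[0,\infty)\times\Sigma$. The functions $m_0$ and $m_2$ are even, $m_1$ is odd, and $m_1^2\le m_0m_2$ by the Cauchy--Schwarz inequality. We have
\begin{equation}\label{eq:moments}
m_0=(1+V^2)F^t,\qquad Em_0+Vm_1=0,\qquad\partial_tm_0=-(N+VE)m_1-(1+V^2)m_2.
\end{equation}
The second identity holds because the curves are closed. The third is \eqref{eq:variation} with $\psi=\kappa$. From \eqref{eq:comm} we also get
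\begin{equation}\label{eq:operators}
V(N-EV)=-E(1+V^2),\qquad(N+VE)V=(1+V^2)E.
\end{equation}

By \eqref{eq:moments} and \eqref{eq:operators}, the odd function $(N-EV)F^t-m_1$ is constant on the fibers, so it vanishes. Taking $u=F^t$ in \eqref{eq:variation}, we see that the geodesics of $F^t$ are the curves with $\kappa=m_1/m_0$. Parametrize $\partial D^*_{F^t}$ by the Legendre transform. The resulting contact form, lifted to $\Sigma$, satisfies $\alpha_t(E)=F^t$ and $\alpha_t(V)=0$. Its Reeb field is therefore
\[
R_t=\frac1{F^t}\Big(E+\frac{m_1}{m_0}V\Big).
\]

Let $h_t$ be the unique odd function with $Vh_t=m_1$. Both $V$ and $m_1$ change sign under the antipodal map, so $h_t$ descends to the unit tangent bundle of $\RP$. By \eqref{eq:moments} and \eqref{eq:operators}, the operator $1+V^2$ annihilates $\partial_tF^t+Eh_t+m_2$. This function is even, so it is zero. Hence
\begin{equation}\label{eq:monotone}
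(\partial_t\alpha_t+dh_t)(R_t)=\frac1{F^t}\Big(\partial_tF^t+Eh_t+\frac{m_1^2}{m_0}\Big)=-\frac{m_0m_2-m_1^2}{F^t\,m_0}\le0.
\end{equation}
Lemma \ref{lem:deform}, with time reversed, gives $D^*_{F^t}\preceq D^*_{F^0}$.

As $t\to\infty$, the metrics $F^t$ converge uniformly to a metric $F^\infty$ defined by projective lines with weights $w_j$. Keep these lines fixed and deform $\phi$ linearly to the uniform density. This joins $F^\infty$ to a round metric. All metrics on this path have $m_1=0$, so their geodesics are the projective lines. By \eqref{eq:crofton}, each line has length $w=\sum w_j$ throughout. So Lemma \ref{lem:deform} applies with $T=w$ and $h_s=0$, and gives $D^*(w)\preceq D^*_{F^\infty}$. For large $t$ we have $\frac awF^\infty\le F^t$. Therefore $D^*(a)\preceq D^*_{F^t}\preceq D^*_{F^0}$.
\end{proof}

The two lemmas, after rescaling, show that
\begin{equation}\label{eq:finsler}
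D^*(a)\preceq D^*_F\qquad\text{for all }a<\sys(F).
\end{equation}
This proves Theorem \ref{thm:finsler}.

\begin{proof}[Proof of Theorem \ref{thm:dim4}]
View $S^2$ as the unit sphere of imaginary quaternions, and consider
\[
x\longmapsto(q,p)=\Big(\frac{\bar x\,\mathbf j\,x}{|x|^2},\,-\frac14\,\bar x\,\mathbf k\,x\Big).
\]
This is a double covering of the complement of the zero section in $T^*S^2$ by $\mathbb H\setminus\{0\}$. It pulls back $\langle p,dq\rangle$ to $\lambda$, since both forms take the value $\frac12b_1|x|^2$ on the vector $(b_0+b_1\mathbf i+b_2\mathbf j+b_3\mathbf k)x$. Left multiplication by $\mathbf i$ and by $\mathbf j$ sends $(q,p)$ to $(-q,-p)$ and to $(q,-p)$, respectively.

The preimage of a cotangent fiber is a punctured plane $\{zx\mid z\in\R+\R\mathbf j\}$, on which the map is $z\mapsto z^2$ up to a linear isomorphism. The section of $K$ by this plane is an intersection of supporting strips $|\operatorname{Re}(bz)|\le1$. Squaring sends such a strip to the convex region $|b^2\zeta|+\operatorname{Re}(b^2\zeta)\le2$, which is bounded by a parabola. So the fibers of the image of $K$ are convex, with smooth positively curved boundary. By $Q$-invariance, this image descends to $D^*_F$ for a reversible Finsler metric $F$ on $\RP$.

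The map $\partial K\to\partial D^*_F$ is a fourfold covering. So a shortest noncontractible geodesic gives a closed characteristic on $\partial K$ of action at most $4\sys(F)$. The domain corresponding to $D^*(a)$ is $B(4a)$. Lifting the isotopy in \eqref{eq:finsler}, we get $B(4a)\preceq K$ for all $a<\sys(F)$. Thus
\[
c^{\min}(K)\ge4\sys(F)\ge\ehz(K)=c^{\max}(K),
\]
where the last equality is the theorem of \cite{AEK}.
\end{proof}

\section{A family of minimizing loops}\label{sec:loops}

We turn to Theorem \ref{thm:hdim}. For $n=1$ both sides equal the area, so let $n\ge2$. Put $\tau=2\pi/k$ and write $K=\{H\le1\}$, where $H$ is convex, homogeneous of degree two and invariant under $e^{i\tau}$. After rescaling, it suffices to assume that $\ehz(K)>2\pi$ and to embed $B(2\pi)=\{\frac12|x|^2\le1\}$ into $K$.

A map $x:\R\to\C^n$ is \emph{twisted} if $x(t+\tau)=e^{i\tau}x(t)$. It is a \emph{twisted loop} if it is also locally of class $W^{1,2}$. Every twisted map which is locally $L^2$ has a unique twisted primitive. We write $\av$ for the mean of a $\tau$-periodic function of $t$, and put
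\[
\hat x=\av(e^{-it}x),\qquad\A(x)=\tfrac12\av\omega(x,\dot x).
\]
For a twisted loop $x$ and $v\in\C^n$ we have
\begin{equation}\label{eq:twisted}
\av(e^{-it}\dot x)=i\hat x,\qquad\av\omega(e^{it}v,\dot x)=\langle v,\hat x\rangle,\qquad|x(t)-e^{it}\hat x|\le3\tau\av|\dot x|.
\end{equation}
The identities follow by integration by parts. For the inequality, $|e^{i\tau}-1|\,|x(t)|\le\tau\av|\dot x|$ gives $|x|\le2\av|\dot x|$. So $e^{-it}x$ has variation at most $3\tau\av|\dot x|$ over a period.

Let $L(v)=\max_y(\omega(y,v)-H(y))$. Clarke's dual action principle \cite{Cl}, \cite[\S1.5]{HZ} states that every $2\pi$-periodic $W^{1,2}$ loop satisfies
\[
\int_0^{2\pi}L(\dot x)\,dt\ge\frac{\ehz(K)}{2\pi}\int_0^{2\pi}\tfrac12\omega(x,\dot x)\,dt.
\]
So $\Psi(x)=\av L(\dot x)-\A(x)$ is bounded below on twisted loops by a positive multiple of $\av|\dot x|^2$. For $\xi\in\C^n$, define $\rho(\xi)\ge0$ by minimizing over twisted loops:
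\begin{equation}\label{eq:rho}
\rho(\xi)^2=\min_x\big(2\Psi(x)+|\hat x-\xi|^2\big).
\end{equation}
The minimum exists by the direct method. The function $\rho$ is $1$-Lipschitz, and $0<\rho(\xi)\le|\xi|$ for $\xi\neq0$. If $x$ is a minimizer for $\xi$ and $b\ge0$, then $b\,x(\cdot+s)$ is a minimizer for $be^{is}\xi$. Hence $\rho(be^{is}\xi)=b\rho(\xi)$.

Choose one unit vector in each complex line and one minimizer for it, in a Borel measurable way. Extend the choice by the rule above to get a minimizer $x_\xi$ for every $\xi$. We put
\[
\zeta_\xi=\xi-\hat x_\xi,\qquad y_\xi=x_\xi+e^{it}\zeta_\xi,\qquad Y(\xi)=y_\xi(0).
\]
Then $|\zeta_\xi|\le\rho(\xi)$, $\hat y_\xi=\xi$ and $y_\xi(t)=Y(e^{it}\xi)$.

\begin{lem}\label{lem:euler}
We have $\dot x_\xi=i\nabla H(y_\xi)$ and $\A(y_\xi)-\av H(y_\xi)=\frac12\rho(\xi)^2$.
\end{lem}

\begin{proof}
Write $x=x_\xi$, and define $y$ by $\dot x=i\nabla H(y)$. Then $dL(\dot x)=\omega(y,\cdot)$ and $L(\dot x)=\omega(y,\dot x)-H(y)$. By \eqref{eq:twisted}, the Euler--Lagrange equation of \eqref{eq:rho} says that $\av\omega(y-x-e^{it}\zeta_\xi,\dot u)=0$ for all twisted loops $u$. Since $\dot u$ is an arbitrary twisted map, $y=y_\xi$. Consequently
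\[
\Psi(x)=\A(y)-\A(y-x)-\av H(y)=\A(y)-\av H(y)-\tfrac12|\zeta_\xi|^2.\qedhere
\]
\end{proof}

The map $Y$ need not be continuous. The next lemma shows that $Y-\mathrm{id}$ behaves, above the scale $\rho$, like a map with small Lipschitz constant.

\begin{lem}\label{lem:exchange}
Suppose that $\tau\le1/(144n)$. For $\xi,\xi'\in\C^n$ put $\Delta=|\xi-\xi'|+\rho(\xi)+\rho(\xi')$. Then
\begin{gather}
\av|\nabla H(y_\xi)-\nabla H(y_{\xi'})|\le6\sqrt n\,\Delta,\qquad\av|\dot y_\xi-\dot y_{\xi'}|\le7\sqrt n\,\Delta,\label{eq:L1}\\
|Y(\xi)-Y(\xi')-(\xi-\xi')|\le21\,\tau\sqrt n\,\Delta.\label{eq:C0}
\end{gather}
\end{lem}

\begin{proof}
Write $x=x_\xi$, $x'=x_{\xi'}$, $z=\dot x-\dot x'$ and $\Lambda=\av|z|$. For a fixed unit vector $b'$, the second and fourth moments of $\langle b',b\rangle$ over $b\in S^{2n-1}$ are $1/(2n)$ and at most $3/(2n)^2$. By H\"older's inequality, the mean of $|\langle b',b\rangle|$ is at least $1/\sqrt{6n}$. So there is a unit vector $b$ with $\av|\langle e^{-it}z,b\rangle|\ge\Lambda/\sqrt{6n}$.

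Let $P$ be the $\tau$-periodic set of times at which $\langle e^{-it}z,b\rangle>0$. Let $u$ and $v$ be the twisted primitives of $\mathbf 1_Pz$ and $(1-\mathbf 1_P)z$. Then $u+v=x-x'$, and \eqref{eq:twisted} gives
\[
|\hat u-\hat v|\ge\Lambda/\sqrt{6n},\qquad|\hat u+\hat v|\le\Delta.
\]
The loops $x'+u$ and $x'+v$ arise from $x'$ and $x$ by exchanging their velocities on $P$. This does not change the sum of the $L$-terms. Therefore
\[
0\le\Psi(x'+u)+\Psi(x'+v)=\Psi(x)+\Psi(x')+\av\omega(u,\dot v)\le\tfrac12\Delta^2+\langle\hat u,\hat v\rangle+3\tau\Lambda^2,
\]
where the last step uses \eqref{eq:twisted} again. It follows that
\[
\frac{\Lambda^2}{6n}\le|\hat u+\hat v|^2-4\langle\hat u,\hat v\rangle\le3\Delta^2+12\tau\Lambda^2,
\]
and so $\Lambda\le6\sqrt n\,\Delta$. Together with Lemma \ref{lem:euler} and $|\zeta_\xi-\zeta_{\xi'}|\le\Delta$, this gives \eqref{eq:L1}. Applying \eqref{eq:twisted} to $y_\xi-y_{\xi'}$ gives \eqref{eq:C0}.
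\end{proof}

\section{Proof of Theorem \ref{thm:hdim}}\label{sec:hdim}

In this section $C$ denotes positive absolute constants, and we assume that $\tau n^3$ is smaller than a suitable absolute constant. Let $U(\xi)=i\xi$ generate the circle action. A bar over a function or a form denotes its average under this action.

We first average the loops $y_\xi$ at a scale slightly below $\rho$. Convexity keeps the result inside $K$, and the gain $\frac12\rho^2$ in Lemma \ref{lem:euler} will absorb all errors.

\begin{lem}\label{lem:smooth}
On $\C^n\setminus\{0\}$ there are a smooth map $\Phi$ to $\C^n$, homogeneous of degree one and commuting with $e^{i\tau}$, and a smooth $e^{i\tau}$-invariant function $G$, homogeneous of degree two, with the following properties.
\begin{enumerate}
\item[(a)] $H\circ\Phi\le G$ and $\|d\Phi-\mathrm{id}\|\le C\tau n^2$.
\item[(b)] The function $A(\xi)=\A(t\mapsto\Phi(e^{it}\xi))$ satisfies $A-\overline G\ge\rho^2/4$.
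\item[(c)] Let $\beta=dG+(\Phi^*\omega)(U,\cdot)$. There is an $e^{i\tau}$-invariant Borel function $m$ with $\overline m\le Cn^{3/2}\rho$, such that $|\beta(\xi)|\le m(\xi_0)$ whenever $|\xi-\xi_0|\le\rho(\xi_0)/(Cn^{3/2})$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\phi$ be the probability density on $\C^n$ proportional to $\exp(-2n\sqrt{1+|w|^2})$, and let $\E$ denote integration against $\phi(w)\,dw$. We have
\begin{equation}\label{eq:moment}
\E\,e^{2|w|}\le C.
\end{equation}
Indeed, in polar coordinates the radii in $[1,2]$ contribute at least $e^{-6n}$ to the normalizing integral, while $t^{2n-1}e^{2t-2nt}\le e^{-nt/2}$ for $t\ge12$.

Let $\epsilon\in(0,1)$ be an absolute constant, to be fixed in the proof of (b). Smooth $\rho$ by convolution over $U(n)$ and rescale it. This gives a smooth, circle-invariant, $1$-Lipschitz function $r$ of degree one with $\frac12\epsilon\rho\le\sqrt n\,r\le\epsilon\rho$. Define
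\[
p(\xi,\xi')=\frac1{r(\xi)^{2n}}\,\phi\Big(\frac{\xi'-\xi}{r(\xi)}\Big),
\]
\[
\Phi(\xi)=\int Y(\xi')\,p(\xi,\xi')\,d\xi',\qquad G(\xi)=\int H(Y(\xi'))\,p(\xi,\xi')\,d\xi'.
\]
By \eqref{eq:C0}, the map $Y$ has linear growth, so $\Phi$ and $G$ are smooth. They have the stated symmetries, and $H\circ\Phi\le G$ by Jensen's inequality.

Fix $\xi_0\ne0$, put $r_0=r(\xi_0)$ and $\rho_0=\rho(\xi_0)$, and write $\xi'=\xi_0+r_0w$. If $|\xi-\xi_0|\le r_0/(20n)$, then differentiation gives $|d_\xi\log p|\le5n(1+|w|)/r_0$. For these $\xi$ it follows that
\begin{equation}\label{eq:kernel}
p(\xi,\xi')+\frac{r_0}n\,|d_\xi p(\xi,\xi')|\le Ce^{|w|/2}\,p(\xi_0,\xi').
\end{equation}
For the pair $\xi_0,\xi'$ we have $\Delta\le2\rho_0(1+|w|)$. If $\tau n/\epsilon$ is small, then \eqref{eq:C0} gives, for all $t$,
\begin{equation}\label{eq:close}
|y_{\xi'}(t)-y_{\xi_0}(t)|\le2r_0(1+|w|).
\end{equation}

We begin with (b). Since $\phi$ and $r$ are circle-invariant, $\Phi(e^{it}\xi_0)=\E\,y_{\xi'}(t)$ and $\overline G(\xi_0)=\E\av H(y_{\xi'})$. Put $z=y_{\xi'}-y_{\xi_0}$. As $\A$ is quadratic, Lemma \ref{lem:euler} gives
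\[
A(\xi_0)-\overline G(\xi_0)=\tfrac12\E\,\rho(\xi')^2-\E\,\A(z)+\A(\E z).
\]
By \eqref{eq:L1}, \eqref{eq:moment} and \eqref{eq:close}, the last two terms have absolute value at most $C\sqrt n\,r_0\rho_0\le C\epsilon\rho_0^2$. Moreover $\E\,\rho(\xi')\ge(1-C\epsilon)\rho_0$. These constants do not depend on $\epsilon$, so we can now fix $\epsilon$ such that (b) holds.

Next, $\int\xi'p\,d\xi'=\xi$ and $\int d_\xi p\,d\xi'=0$. So \eqref{eq:C0} and \eqref{eq:kernel} give
\[
\|d\Phi(\xi_0)-\mathrm{id}\|\le\int|Y(\xi')-Y(\xi_0)-(\xi'-\xi_0)|\,|d_\xi p|\,d\xi'\le C\tau\sqrt n\,\rho_0\cdot\frac n{r_0}\le C\tau n^2.
\]
This completes the proof of (a).

For (c), put $Y_0=Y(\xi_0)$ and consider the following functions of $\xi'$:
\[
g=\nabla H(Y)-\nabla H(Y_0),\qquad b=H(Y)-H(Y_0)-\langle\nabla H(Y_0),Y-Y_0\rangle.
\]
By convexity and \eqref{eq:close}, we have $0\le b\le\langle g,Y-Y_0\rangle\le2r_0(1+|w|)|g|$. Lemma \ref{lem:euler} gives $d\Phi(U)=i\int(\nabla H(Y)+\zeta_{\xi'})\,p\,d\xi'$. Therefore
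\[
\beta=\int b\;d_\xi p\,d\xi'-\Big\langle\int(g+\zeta_{\xi'})\,p\,d\xi',\ d\Phi\,\cdot\Big\rangle.
\]
By \eqref{eq:kernel}, for $|\xi-\xi_0|\le r_0/(20n)$ we obtain
\[
|\beta(\xi)|\le m(\xi_0):=C\rho_0+Cn\,\E\big(e^{|w|}\,|\nabla H(Y(\xi_0+r_0w))-\nabla H(Y(\xi_0))|\big).
\]
Replace $(\xi_0,w)$ by $(e^{it}\xi_0,e^{it}w)$ and average over $t$. Then \eqref{eq:L1} and \eqref{eq:moment} give $\overline m\le Cn^{3/2}\rho$.
\end{proof}

We now join the ball to the inscribed domain $\Phi(\{G\le1\})\subset K$. For $s\in[0,1]$ put
\[
\lambda_1=\Phi^*\lambda,\qquad\lambda_0=\overline{\lambda_1},\qquad\lambda_s=(1-s)\lambda_0+s\lambda_1,\qquad G_s=(1-s)A+sG.
\]
By Lemma \ref{lem:smooth}, we have $G_s>0$ and $\|d\lambda_s-\omega\|\le\frac12$. Also $\lambda_0(U)=A$, and hence $d\lambda_0(U,\cdot)=-dA$.

The pairs $(\lambda_s,G_s)$ define star-shaped domains in the standard $\C^n$, as follows. Let $\lambda'$ be a one-form which scales like $\lambda$ under dilations, vanishes on the radial direction, and satisfies $\|d\lambda'-\omega\|\le\frac12$. Moser's argument along the segment from $\lambda$ to $\lambda'$ gives a diffeomorphism $M(\lambda')$ of $\C^n\setminus\{0\}$ which commutes with dilations and pulls back $\lambda$ to $\lambda'$. It depends smoothly on $\lambda'$, it is the identity for $\lambda'=\lambda$, and it is circle-equivariant if $\lambda'$ is invariant. The maps $\Phi_s=(1-s)\,\mathrm{id}+s\Phi$ are diffeomorphisms by Lemma \ref{lem:smooth}(a). We set
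\[
\chi_s=\Phi_s\circ M(\Phi_s^*\lambda)^{-1}\circ M(\lambda_s),\qquad X_s=\chi_s(\{G_s\le1\})\cup\{0\}.
\]
Then $\chi_s^*\lambda=\lambda_s$. Since $\chi_1=\Phi$, we have $X_1\subset K$. Since $\chi_0$ is circle-equivariant, $\frac12|\chi_0|^2=\lambda_0(U)=A$, and so $X_0=B(2\pi)$.

It remains to check the hypothesis of Lemma \ref{lem:deform}. The contact form of $\partial X_s$ corresponds to $\alpha_s=\lambda_s/G_s$ on the sphere of rays. Its Reeb field is the projection of the Hamiltonian vector field $R_s$ of $G_s$ with respect to $d\lambda_s$. We have $d\lambda_s(U-R_s,\cdot)=s\beta$, so
\begin{equation}\label{eq:speed}
|R_s-U|\le2|\beta|.
\end{equation}

For an $e^{i\tau}$-invariant form or function $\mu$, put
\[
I\mu=\frac1\tau\int_0^\tau\Big(t-\frac\tau2\Big)(e^{it})^*\mu\,dt,\qquad\text{so that}\qquad I\mathcal L_U\mu=\mu-\overline\mu.
\]
Cartan's formula gives $\mathcal L_U\lambda_1=\beta+d(\lambda_1(U)-G)$. Hence $\lambda_1-\lambda_0=\eta+df$, where $\eta=I\beta$ and $f=I(\lambda_1(U)-G)$. From $\beta(U)=\mathcal L_UG$ and Lemma \ref{lem:smooth}(c) we get
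\[
\eta(U)=G-\overline G,\qquad|\eta|\le\tau\,\overline m\le C\tau n^{3/2}\rho.
\]
Take $h_s=-f/G_s$. On $\{G_s=1\}$, Lemma \ref{lem:smooth}(b) and \eqref{eq:speed} give
\begin{equation}\label{eq:u}
\begin{split}
u_s=(\partial_s\alpha_s+dh_s)(R_s)&=\eta(R_s)-(G-A)\\
&=A-\overline G+\eta(R_s-U)\ \ge\ \tfrac14\rho^2-C\tau n^{3/2}\rho\,|\beta|.
\end{split}
\end{equation}

Let $\xi(t)$, $t\in[0,\tau]$, be a trajectory of $R_s$ on $\{G_s=1\}$ starting at $\xi_0$, and put $\rho_0=\rho(\xi_0)$. As long as $|\xi(t)-e^{it}\xi_0|$ is within the radius $\rho_0/(Cn^{3/2})$ of Lemma \ref{lem:smooth}(c), we have $|\beta(\xi(t))|\le m(e^{it}\xi_0)$. By \eqref{eq:speed}, during that time
\[
|\xi(t)-e^{it}\xi_0|\le2\int_0^t|\beta(\xi(t'))|\,dt'\le2\tau\,\overline m(\xi_0)\le C\tau n^{3/2}\rho_0.
\]
Since $\tau n^3$ is small, the right side is less than half of that radius. So these estimates hold on all of $[0,\tau]$. In particular $\frac12\rho_0\le\rho(\xi(t))\le2\rho_0$. Integrating \eqref{eq:u}, we find
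\[
\int_0^\tau u_s(\xi(t))\,dt\ge\tau\rho_0^2\Big(\frac1{16}-C\tau n^3\Big)>0.
\]
Lemma \ref{lem:deform} with $T=\tau$ gives $B(2\pi)=X_0\preceq X_1\subset K$. All the smallness conditions on $\tau=2\pi/k$ hold once $k\ge C_0n^3$ for a large absolute constant $C_0$. This proves Theorem \ref{thm:hdim}. \qed

\end{document}
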